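\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathsf B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\x}{\mathbf x}
\newcommand{\z}{\mathbf z}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\eps}{\varepsilon}

\title{Universality of the parking transition beyond Galton--Watson trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the parking process with Poisson arrivals of mean $m$ on a one-ended unimodular random tree. Its critical behavior is known for Galton--Watson trees and related solvable models, where generating functions satisfy exact equations. We replace the branching property by a polynomial mixing assumption on the shape of the tree, and prove that the critical behavior is unchanged.

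Below a threshold $m_c$, the flux of cars through a vertex has all its moments. At $m_c$ its tail is asymptotic to $Cp^{-3/2}$, the size of the fully parked tree at a vertex has a tail of order $n^{-3/4}$, and the flux along a ray converges to a reflected $3/2$-stable process. Above $m_c$, the density of cars that never park is asymptotic to $C'(m-m_c)^2$. We verify the assumption for the uniform spanning forest of $\Z^d$, $d\ge9$. The proof rests on an approximate quadratic equation: the square of the Laplace exponent of the input along a ray is a polynomial, up to a relative error that decays like a power.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines the critical exponents of the parking process on a class of random trees for which no branching property and no exact enumeration are available. We start with the definitions and results. Their relation to the enumeration of fully parked trees is described in Section~\ref{s:back}.

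\subsection{Definitions and main results}

Let $(T,o)$ be a random rooted tree with one end. Each vertex $v$ starts a unique infinite \emph{ray} $v=v_0,v_1,v_2,\dots$. We call $v_1$ the parent of $v$, and the other neighbors of $v$ its children. Let $T_v$ be the finite subtree of the vertices whose ray contains $v$, and let $V_v=|T_v|$. For $t\ge1$, the $t$-th \emph{bush} is $\B_t=T_{o_t}\setminus T_{o_{t-1}}$, rooted at $o_t$.

At each vertex $v$ arrive $A_v$ cars, where the $A_v$ are independent Poisson variables of mean $m$. A car follows the ray of its arrival vertex and parks at the first empty vertex, if there is one. The \emph{flux} $\varphi_v$ is the number of cars going from $v$ to its parent:
\[
\varphi_v=\Big(A_v-1+\sum_{u:\,u_1=v}\varphi_u\Big)_+ .
\]
Let $\mathfrak c$ be the cluster of occupied vertices of $T_o$ that contains $o$ (empty if $o$ is empty). It is a \emph{fully parked tree} with overflow $\varphi_o$. The density of cars that never park, and the density of infinite occupied clusters, are
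\[
j(m)=m-\PP(o\text{ is occupied}),\qquad \theta(m)=\PP(o_t\text{ is occupied for all }t\ge0).
\]

Two sequences of finite rooted trees are \emph{$g$-close} if they become equal after deleting from each an initial segment with at most $g$ vertices in total. Given $\kappa>0$, a finite rooted tree $\mathfrak t$ is \emph{$g$-good} if the conditional law of $(\B_t)_{t\ge1}$ given $T_o=\mathfrak t$ can be coupled with its unconditional law so that the two sequences are $g$-close with probability at least $1-g^{-\kappa}$.

\paragraph{Assumption $(*)$.} The tree $(T,o)$ is unimodular \cite{AL} and one-ended, and its degrees are at most $\Delta<\infty$. Moreover:
\begin{itemize}
\item[(V)] $\PP(V_{o_t}\ge n)\le C(t+1)/\sqrt n$ for all $t\ge0$ and $n\ge1$.
\item[(M)] For some $\kappa>0$ and every $N$, we have $\PP(T_o\text{ is not $g$-good})=O(g^{-N})$ as $g\to\infty$.
\end{itemize}

Our first result describes the transition on every such tree.

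\begin{theorem}[Universality]\label{t:main}
Under Assumption $(*)$ there are $m_c\in(0,1)$ and $C_1,C_2,C_3\in(0,\infty)$ such that:
\begin{enumerate}
\item[(i)] If $m<m_c$, then $j(m)=\theta(m)=0$ and $\varphi_o$ has finite moments of all orders. The proportion of empty vertices among $o_1,\dots,o_t$ converges in probability to a constant $D(m)>0$.
\item[(ii)] If $m=m_c$, then $j(m)=\theta(m)=0$, and
\[
\PP(\varphi_o\ge p)\sim C_1\,p^{-3/2},\qquad \PP(|\mathfrak c|\ge n)\asymp n^{-3/4}.
\]
The process $(n^{-2/3}\varphi_{o_{\lfloor nt\rfloor}})_{t\ge0}$ converges in law, for the Skorokhod topology, to a centered spectrally positive $3/2$-stable process reflected at its infimum.
\item[(iii)] If $m>m_c$, then $j(m),\theta(m)>0$, and $\PP(\varphi_o\ge p)\sim C(m)\,p^{-1/2}$ with $C(m)\in(0,\infty)$.
\item[(iv)] As $\eps\downarrow0$,
\[
D(m_c-\eps)\sim C_2\,\eps^{1/2},\qquad j(m_c+\eps)\sim C_3\,\eps^2,\qquad \theta(m_c+\eps)\sim 2C_3\,\eps .
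\]
\end{enumerate}
\end{theorem}

Our second result provides an example in finite dimension.

\begin{theorem}[Uniform spanning forest]\label{t:usf}
For every $d\ge9$, the tree of the origin in the uniform spanning forest of $\Z^d$ satisfies Assumption $(*)$, and hence the conclusions of Theorem~\ref{t:main}.
\end{theorem}

\subsection{Discussions and corollaries}

\paragraph{About Assumption $(*)$.} The assumption does not involve the cars. It contains no small parameter, and any $\kappa>0$ is allowed. It holds for the limit, seen from a uniform vertex, of large critical Galton--Watson trees with bounded offspring \cite{Ald}. There the bushes are i.i.d.\ and independent of $T_o$. In that case Curien and H\'enard \cite{CH} found $D(m)^2=(1-m)^2-\Sigma^2m^2$, where $\Sigma^2$ is the offspring variance. In general we have no formula for $m_c$, and the proof does not need one.

\paragraph{Finite trees.} The number of cars that leave a finite tree is the number of cars minus the number of occupied vertices. Its mean per vertex is therefore continuous under local convergence to a one-ended limit. The uniform spanning tree of a large torus converges locally to the uniform spanning forest, so we obtain:

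\begin{corollary}
Let $d\ge9$. On the uniform spanning tree of $(\Z/n\Z)^d$, rooted at a fixed vertex, the mean number of cars that fail to park is $(j(m)+o(1))n^d$. Here $j$ vanishes exactly on $[0,m_c]$, and $j(m_c+\eps)\sim C_3\eps^2$.
\end{corollary}

\paragraph{Idea of the proof.} At large scales, the input of cars along a ray resembles a L\'evy process, with some Laplace exponent $\psi$. By mass transport, its jump measure is proportional to the law of the flux. Counting how a large flux is created and destroyed then shows that $\psi^2$ is close to a polynomial $P_m$ of degree at most four (Proposition~\ref{p:global}). The three phases correspond to $P_m$ vanishing at $0$ to order $2$, $3$ and $1$. Part (iv) needs the coefficient of $\lambda^2$ in $P_m$ to vanish linearly at $m_c$. We deduce this from convexity in $m$.

\paragraph{What is not proved.} We expect Theorem~\ref{t:main} to hold for the spanning forest in dimensions $5\le d\le8$ as well. Our coupling fails there, because distinct trees of the forest touch infinitely often \cite{BKPS}. We also treat only Poisson arrivals, so the non-generic phases of \cite{Chen} do not occur.

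\subsection{Motivation and background}\label{s:back}

\paragraph{Fully parked trees.} Chen \cite{Chen} enumerated fully parked plane trees with a general arrival law, by solving a quadratic equation with one catalytic variable. In the generic phase of that model, the overflow has tail exponent $3/2$, and an overflow $p$ goes with a size of order $p^2$. Thus the exponents do not depend on the law of the cars. Theorem~\ref{t:main}(ii) shows that they do not depend on the law of the tree either. Our polynomial $P_m$ plays the part of the discriminant in \cite{Chen}.

\paragraph{Previous works.} Lackner and Panholzer \cite{LP} discovered the transition on Cayley trees, that is, on uniform spanning trees of complete graphs. Goldschmidt and Przykucki \cite{GP} explained it by a random walk along an infinite spine. Curien and H\'enard \cite{CH} used this walk to locate the transition on critical Galton--Watson trees of finite variance; see also \cite{Con1}. Our process $Z$ below is a dependent version of their walk. Jones \cite{Jones} found the tail exponents of the flux on binary Galton--Watson trees, used as a tractable substitute for a drainage network on a lattice.

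Contat and Curien \cite{CC1} described the critical window on Cayley trees through an exact coupling with a random graph. Contat \cite{Con2} built such a coupling for trees with given degrees. The closest universality result is that of Contat and Curien \cite{CC2}, which covers positive catalytic equations of any finite order. It also determines an exponent from a consistency relation for a random walk along the branches. All these results on exponents use exact independence or exact enumeration. Parking on supercritical trees \cite{ACCH} and on recursive trees \cite{CL} behaves differently, and so does the model in which cars perform random walks \cite{DGJLS,BP}.

A related model of aggregation with evaporation is predicted in physics to have mean-field exponents in high dimension \cite{MKB,Raj}; its phase diagram is studied in \cite{CRTZ}. For the spanning forest, we use estimates from \cite{BLPS,BKPS,Hut}.

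\paragraph{Outline of sections.} Section~\ref{s:walk} constructs an approximate generator for the input along a ray. Section~\ref{s:coll} studies collisions between large subtrees, and Section~\ref{s:quad} derives the quadratic equation. Theorem~\ref{t:main} is proved in Section~\ref{s:proof}. Section~\ref{s:usf} proves Theorem~\ref{t:usf} and can be read on its own. Appendix~\ref{s:app} contains a lemma on perturbed linear recursions.

\section{The walk along a ray}\label{s:walk}

We assume $(*)$ until Section~\ref{s:usf}. Bushes now carry their cars, and $\cF_t$ is generated by $T_o,\B_1,\dots,\B_t$ with their cars. The \emph{tributaries} at time $t$ are the children of $o_t$ other than $o_{t-1}$. Set $U_t=V_{o_t}-V_o$, $Z_0=0$, and
\[
Z_t-Z_{t-1}=A_{o_t}-1+\sum_{u\text{ tributary at time }t}\varphi_u\ \ge-1 .
\]
Then
\begin{equation}\label{e:lindley}
\varphi_{o_t}=\varphi_o+Z_t+\big(-\varphi_o-\min_{i\le t}Z_i\big)_+ ,
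\end{equation}
and the last term counts the empty vertices among $o_1,\dots,o_t$.

\subsection{Mass transport and the threshold}

For nonnegative functions $F$ and $G$ of the tree with its cars, unimodularity gives
\begin{equation}\label{e:mt}
\EE F(o,o_t)=\EE\sum_{u:\,u_t=o}F(u,o),\qquad \sum_{t\ge0}\EE G(o_t)=\EE[V_o\,G(o)].
\end{equation}
The first identity yields a Markov property: given $\cF_t$, on the event $T_{o_t}=\mathfrak t$, the sequence $(\B_{t+i})_{i\ge1}$ has the law of $(\B_i)_{i\ge1}$ given $T_o=\mathfrak t$. From (V) and the second identity with $G(v)=\mathbf 1_{V_v\le n}$, we get
\begin{equation}\label{e:vol}
\EE\min(V_{o_t},n)\le C(t+1)\sqrt n,\qquad \PP(V_{o_t}\le n)\le C\sqrt n/t,\qquad \EE\min(V_o,n)\asymp\sqrt n .
\end{equation}

\begin{lemma}\label{l:j}
Almost surely $Z_t/V_{o_t}\to j(m)$. Moreover $j(m)=\int_0^m\theta$, and $m_c:=\max\{m:j(m)=0\}$ lies in $(0,1)$.
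\end{lemma}

\begin{proof}
Partition $T$ into the maximal subtrees $T_v$ with at most $n$ vertices and the remaining singletons. Let $J_n$ be the average of $A_u-\mathbf 1_{u\text{ occupied}}$ over the class of $o$. The partitions get coarser with $n$, so by unimodularity $(J_n)$ is a reverse martingale with mean $j(m)$. Let $J$ be its limit. When the class of $o$ is $T_{o_t}$, conservation of cars gives $J_n=\varphi_{o_t}/V_{o_t}$, and every $t$ occurs in this way.

By \eqref{e:vol} and Borel--Cantelli along dyadic times, $t/V_{o_t}\to0$. Hence $J=\lim Z_t/U_t$ by \eqref{e:lindley}. This limit is unchanged by deleting finitely many bushes. By (M) and the Markov property, $J$ is independent of every $\cF_t$, so it is constant.

Given $T$, the derivative in $m$ of the mean of $\varphi_v$ is the mean number of $u\in T_v$ whose path to $v$ is entirely occupied. So the derivative of $\EE[J_n;V_o\le n]$ is the probability that $V_o\le n$ and that the ray of $o$ is occupied within the class of $o$. Letting $n\to\infty$ gives $j=\int\theta$.

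Leaves are empty with positive probability, so $j(1)>0$. If the ray of $o$ is occupied, then $o$ lies in arbitrarily large connected sets $S$ that receive at least $|S|$ cars. For $|S|=n$ there are at most $(e\Delta)^n$ connected sets containing $o$, and each has this property with probability at most $(em)^n$. Thus $\theta(m)=0$ for small $m$.
\end{proof}

\subsection{Restarting the walk}

From now on $m$ ranges over a fixed compact interval of $(0,\infty)$, and $y$ is a large parameter, the scale of the flux. The constants $c,C$ do not depend on $m$ or $y$. A quantity is \emph{negligible} if it is $O(y^{-N})$ for every $N$. All times are bounded by a fixed power of $y$. We omit integer parts.

\begin{lemma}[Restart]\label{l:restart}
There is $\beta\in(0,1/10]$ such that the following holds with $\delta=\delta(y)=y^{-\beta}$. Let $\sigma$ be a stopping time and let $t$ be $\cF_\sigma$-measurable. Outside a negligible event of $\cF_\sigma$, the conditional law of $(\B_{\sigma+1},\dots,\B_{\sigma+t})$ given $\cF_\sigma$ can be coupled with the unconditional law of $(\B_1,\dots,\B_t)$ as follows. With probability at least $1-\delta^4$, the two sequences coincide after deleting initial and final segments that contain at most $\sqrt y$ vertices and cars in all.
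\end{lemma}

\begin{proof}
Let $g=y^{1/20}$. By \eqref{e:mt} and (V), the probability that some $T_{o_i}$ with $i\le y^K$ is not $g$-good is at most $n\,\PP(T_o\text{ is not $g$-good})+Cy^K/\sqrt n$, for every $n$. By (M) it is negligible.

We may therefore couple the bushes after $\sigma$ with an unconditional copy $(\B'_i)$ so that they are $g$-close with probability $1-g^{-\kappa}$. The indices are shifted by at most $g$, so the unmatched final bushes are among the $\B'_i$ with $|i-t|\le g$. Apply goodness to the copy at time $(t-g-1)_+$, and then (V). This shows that these bushes have at most $2g^4$ vertices, with probability $1-O(g^{-\kappa}+g^{-1})$. Give the same cars to matched bushes. The unmatched ones have $O(y^{1/5})$ vertices, so they receive $O(y^{1/5})$ cars outside a negligible event.
\end{proof}

For example, if $n\ge cy$ and $\delta^2\le t/\sqrt n\le1$, then
\begin{equation}\label{e:vol2}
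\EE\min(U_t/n,1)\asymp t/\sqrt n .
\end{equation}
The upper bound is in \eqref{e:vol}. For the lower bound, \eqref{e:vol} shows that the expectation is at least $1/2$ at time $K\sqrt n$, for a large constant $K$. Cut this time into intervals of length $t$, and use subadditivity and Lemma~\ref{l:restart}.

The next lemma says that a large flux has to be built in many stages.

\begin{lemma}[Climbing]\label{l:climb}
Let $n\le p^K$, and let $I\ge1$ be such that $p':=p(4\Delta)^{-I}/2\ge\sqrt p$. Suppose that for each $y\in[p',p]$ there is $t\le p^K$ such that, with probability at least $1-\eps$,
\[
\max_{i\le t}Z_i\le y/2\qquad\text{and}\qquad \big(Z_t\le-2y\ \text{ or }\ U_t\ge2n\big).
\]
Suppose also that $n\ge p$. Then $\PP(\varphi_o\ge p,\,V_o\le n)\le n(\eps+\delta(p')^4)^I+O(p^{-N})$ for every $N$.
\end{lemma}

\begin{proof}
We may assume that $A_v\le p'$ on $T_o$. Descend from $o$ through children of largest flux, and let $w$ be the last vertex before the flux drops below $p'$. From $w$ to $o$ the flux starts below $2\Delta p'$, stays positive, and is multiplied by at most $2\Delta$ at each step.

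Let $y_i=(4\Delta)^ip'$ for $1\le i\le I$. When the flux first reaches $y_i/(2\Delta)$, it is at most $y_i$. It must then reach $2y_i=y_{i+1}/(2\Delta)$ while staying positive, and before the volume exceeds $n$. Seen from $w$, each of these $I$ stages has conditional probability at most $\eps+\delta(p')^4$, by Lemma~\ref{l:restart}. Apply \eqref{e:mt}, and sum over the at most $n$ possible distances from $w$ to $o$.
\end{proof}

\subsection{The approximate generator}

For $s\ge0$, define a signed measure on $\R$ by
\[
\Lambda^s_t(f)=\EE[f(Z_t)e^{-sU_t}]-f(0),\qquad \Lambda_t=\Lambda_t^0 .
\]
The parameter $s$ is needed only in Section~\ref{s:near}. Let $\cT^k_y$ be the set of functions with $|f^{(i)}|\le y^{-i}$ for $0\le i\le k$, and let $\|\Lambda\|_y=\sup_{f\in\cT_y^2}|\Lambda(f)|$. By Taylor's formula, for $Y\ge y$,
\begin{equation}\label{e:norm}
\|\Lambda_t\|_y\asymp \EE\min(Z_t^2/y^2,1)+|\EE\sin(Z_t/y)|\asymp\sup_{f\in\cT^4_y}|\Lambda_t(f)|,\qquad
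\|\Lambda\|_Y\le\|\Lambda\|_y\le\frac{Y^2}{y^2}\|\Lambda\|_Y .
\end{equation}
Let $b=b(y)$ be the first time at which $\|\Lambda_b\|_y\ge\delta$, and set
\[
q=q(y)=\delta/b,\qquad \cL^s_y=\Lambda^s_b/b,\qquad \cL_y=\cL^0_y,\qquad \bZ_t=(Z_t/y,\ q^2U_t).
\]
Thus $1/q$ is the time that $Z$ needs to move by $y$. We use the maximum norm on $\R^2$. We have
\[
cy^{-3}\le q\le Cy^{-1/2}.
\]
For the upper bound, $|Z_t|$ is at most the number of vertices and cars in the first $t$ bushes, so $\|\Lambda_t\|_y\le Ct/\sqrt y$. For the lower bound, the cars arriving on the ray itself give $\PP(|Z_t|\le y)\le Cy/\sqrt t$.

Restarting at time $b-1$ shows that $\|\Lambda_b\|_y\le2\delta$. The measures $\Lambda^s_t$ and $\Lambda_t$ differ by at most $Ct\sqrt s$ in total variation. So $\|\Lambda^s_t\|_y\le C\delta$ for $t\le b$ and $s\le Cq^2$.

\begin{lemma}\label{l:lin}
For $t\le C/q$, $s\le Cq^2$, $f\in\cT^4_y$ and $a\in[\delta,1]$,
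\begin{gather}
|\Lambda^s_t(f)-t\cL^s_y(f)|\le C(t^2q^2+\delta),\qquad \|\Lambda_t\|_y\le C(tq+\delta),\label{e:lin}\\
\PP\big(\max_{i\le t}|\bZ_i|\ge a\big)\le Ca^{-2}(tq+\delta).\label{e:max}
\end{gather}
\end{lemma}

\begin{proof}
Write $t=kb+r$ with $r<b$, and let $\Pi_t(f)=\Lambda_t^s(f)+f(0)$. By Lemma~\ref{l:restart}, $\Pi_t(f)=(\Pi_r*\Pi_b^{*k})(f)+O(\delta^3)$. Removing $\Pi_r$ costs $O(\delta)$, and
\[
\Pi_b^{*k}(f)-f(0)-k\Lambda_b^s(f)=\sum_{0\le i<i'<k}(\Pi_b^{*i}*\Lambda^s_b*\Lambda^s_b)(f)=O(k^2\delta^2).
\]
With \eqref{e:norm}, this gives \eqref{e:lin}. In particular $\PP(|Z_i|\ge ay/3)\le Ca^{-2}(tq+\delta)$ for $i\le t$, and we may assume that this bound is below $1/4$. Restarting when $|Z|$ first reaches $ay$ gives $\PP(\max_{i\le t}|Z_i|\ge ay)\le2\PP(|Z_t|\ge ay/2)$, up to a negligible term. The second coordinate of $\bZ$ is handled by (V).
\end{proof}

\begin{lemma}[Change of scale]\label{l:comp}
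If $y\le Y\le\delta^{-1/50}y$, then $c(y/Y)^2q(y)\le q(Y)\le Cq(y)$, and
\[
|\cL^s_Y(f)-\cL^s_y(f)|\le C\delta^{1/4}q(Y)\qquad\text{for }f\in\cT^4_Y,\ s\le q(Y)^2 .
\]
This remains true if $q(Y)$ and $\cL^s_Y$ are computed for a parameter $m'$ with $|m-m'|\le y^{-20}$.
\end{lemma}

\begin{proof}
Take $t=\eps/\max(q(y),q(Y))$ with a small constant $\eps$. By \eqref{e:norm} and \eqref{e:lin}, the norm of $\Lambda_t$ is at least $c\eps$ at the scale where the maximum is attained. The upper bound in \eqref{e:lin} at the other scale gives the first claim, again by \eqref{e:norm}.

Next take $t=\sqrt\delta/q(y)$. By \eqref{e:lin}, both $\cL_y^s(f)$ and $\cL_Y^s(f)$ are within $C\sqrt\delta\,q(y)$ of $\Lambda^s_t(f)/t$, which gives the second claim. Finally, replacing $m$ by $m'$ changes $\Lambda^s_t$ by at most $Ct|m-m'|^{1/2}\le\delta$ in total variation, by \eqref{e:vol}.
\end{proof}

Let $a=\delta^{1/10}$. The \emph{moves} of the ray are the successive times at which $\bZ$ is at distance at least $a$ from its value at the previous move (or at time $0$). By \eqref{e:max} and Lemma~\ref{l:restart}, up to a negligible term,
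\begin{equation}\label{e:moves}
\PP(\text{at least $I$ moves by time }t)\le\big(Ca^{-2}(tq+\delta)\big)^I .
\end{equation}
The same bound holds conditionally on $\cF_0$, outside a negligible event. Since $Z$ has no step below $-1$, it follows that $\PP(Z_t\le-y)$ is negligible for $t\le C\sqrt\delta/q$. We define the \emph{Laplace exponent at scale $y$} by
\[
\psi_y(\lambda,s)=\cL^s_y\big(x\mapsto e^{-\lambda\max(x,-y)}\big),\qquad \psi_y(\lambda)=\psi_y(\lambda,0),\qquad 0\le\lambda\le1/y .
\]
It is convex in $\lambda$. At a negligible cost the test function can be smoothed below $-y$, so Lemmas~\ref{l:lin} and~\ref{l:comp} apply to $\psi_y$. Moreover
\begin{equation}\label{e:coer}
\max_{\lambda\le1/y}|\psi_y(\lambda)|\asymp q .
\end{equation}
To see the lower bound, let $X=\max(Z_b/y,-1)$ and $W=1-e^{-X/2}$. Then $\EE W=-b\psi_y(1/2y)$ and $\EE W^2=b(\psi_y(1/y)-2\psi_y(1/2y))$, while $|f(X)-f(0)-2f'(0)W|\le CW^2$ for $f\in\cT_1^2$.

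\section{Collisions between large subtrees}\label{s:coll}

We keep $a=\delta^{1/10}$. The \emph{state} of a vertex is $\x_v=(\varphi_v/y,\,q^2V_v)$, and its \emph{size} is $|\x_v|$. By \eqref{e:lindley}, $\x_{o_t}\ge\x_o+\bZ_t$ in each coordinate. A tributary of size $r$ causes a step of $\bZ$ of norm at least $r-1/y$. A \emph{fork} is a vertex with two children of size at least $a$. A \emph{double tributary} is a pair of tributaries of size at least $a$ arriving at the same time.

\begin{lemma}\label{l:dens}
(1) $\PP(|\x_o|\ge r)\le Cq/r^2$ for $r\in[a/2,1]$.\quad (2) $\PP(o\text{ is a fork})\le Cq^2/a^4$.\\
(3) The probability of a double tributary by time $b$ is at most $C\delta^2/a^4$.
\end{lemma}

\begin{proof}
(1) Let $t=cr^2/q$. Call $v$ \emph{calm} if, seen from $v$, we have $\max_{i\le t}|\bZ_i|\le r/10$ and $U_t\ge c't^2$. For small $c$ and $c'$, the root is calm with conditional probability at least $1/2$ given $\cF_0$, outside a negligible event. This follows from \eqref{e:vol}, \eqref{e:max} and Lemma~\ref{l:restart}.

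The path $v_0,\dots,v_t$ of a calm vertex has no tributary of size at least $r/2$. If it starts with size at least $3r/4$, it keeps size at least $r/2$. Hence distinct calm vertices of size at least $r$ have distinct $v_t$. By \eqref{e:mt}, the probability that $o$ is such a vertex is at most $\PP(V_o\ge c't^2)\le C/t$.

(2) Take $r=a$. The paths of distinct calm forks are disjoint. Indeed they cannot merge, and neither can run through the starting point of the other, since a large tributary would arrive in either case. By \eqref{e:mt}, $t\,\PP(o\text{ is a calm fork})\le\PP(|\x_o|\ge a/2)$.

(3) Let $p$ be this probability. Let $\sigma$ be the first time at which $V_{o_\sigma}>Kb^2$, with $K$ such that $\PP(\sigma\le b)\le1/2$. A double tributary at a time $t\le\sigma$ makes $o_t$ a fork with $V_{o_{t-1}}\le Kb^2$. By \eqref{e:mt}, the mean number of such $t$ is at most $Kb^2\Delta\,\PP(o\text{ is a fork})$. Restarting at $\sigma$ gives $p\le C\delta^2/a^4+p/2+\delta^4$.
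\end{proof}

Fix a small constant $r_0\le1/2$, to be chosen in Lemma~\ref{l:prop}. The next lemma is the central estimate. It expresses that a large state comes either from one large subtree or from the collision of two.

\begin{lemma}[Balance]\label{l:bal}
Let $H$ be a function on $(\R\times\R_+)^2$ and $f$ a function on $\R\times\R_+$, both bounded by $C$ and $C$-Lipschitz, such that
\[
H(\x,\z)+H(\z,\x)=f(\x+\z).
\]
Assume that $H(\x,\z)=0$ when $|\x|<r_0$, and that $f(\x)=0$ when the first coordinate of $\x$ is below $r_0$. If $\bZ'_b$ is a copy of $\bZ_b$ independent of $\x_o$, then
\[
|\EE H(\x_o,\bZ'_b)-\EE f(\x_o)|\le Ca\delta q .
\]
\end{lemma}

\begin{proof}
By Lemmas~\ref{l:restart} and~\ref{l:dens}(1), replacing $\bZ'_b$ by $\bZ_b$ costs $O(\delta^4q)$. Call $u$ an \emph{entry} if $u_b=o$, and let $\z_u$ be the value of $\bZ_b$ seen from $u$. By \eqref{e:mt}, it suffices to bound $\EE|\Sigma|$, where
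\[
\Sigma=\sum_{u\text{ entry}}H(\x_u,\z_u)-f(\x_o).
\]

\emph{Large states come from large entries.} The \emph{block} is the set of vertices of $T_o$ within distance $b$ of $o$. Let $E$ be the event that some $w$ in the block has $A_w>\sqrt y$, or that its ray makes $I$ moves within $b$ steps. By \eqref{e:mt} and \eqref{e:moves}, $\PP(E)\le y^{-5}$ for a large constant $I$. Put $r=r_0(4\Delta)^{-I-3}$, and call an entry \emph{big} if its size is at least $r$. We claim that outside $E$,
\begin{equation}\label{e:casc}
\text{if $v$ is in the block and }|\x_v|\ge r_0/(4\Delta),\text{ then $T_v$ contains a big entry.}
\end{equation}
Otherwise, descend from $v$ through children of largest size to the first vertex $w$ of size below $r$. It lies in the block. From $w$ to $v$ the size is multiplied by at most $2\Delta$ at each step. So there are $I$ disjoint time intervals in each of which it increases by at least $r$. By \eqref{e:lindley}, each of them contains a move, which is impossible outside $E$.

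\emph{Wild entries.} A big entry is \emph{wild} if its ray makes two moves, or has a double tributary, within $b$ steps. Otherwise it is \emph{tame}. By \eqref{e:moves} and Lemmas~\ref{l:restart} and~\ref{l:dens}, the mean number of wild entries is at most $Cq\delta^2/a^4\le Ca\delta q$.

Along a tame path $Z/y\ge-3a$, so the size stays above $r/2$. When two tame paths merge, both therefore make a move. Three tame entries would force two moves or a double tributary on one of their paths. So there are at most two, and $|\Sigma|\le C(1+\#\{\text{wild entries}\})$. It remains to treat the case where $E$ fails and no entry is wild.

\emph{No big entry.} Then $\Sigma=0$ by \eqref{e:casc}.

\emph{One big entry $u$.} If $|\z_u|\ge r_0$, the only move of $u$ is a step of norm at least $r_0-2a$. It brings a tributary of size at least $r_0/(4\Delta)$, hence a second big entry by \eqref{e:casc}. So $|\z_u|<r_0$, and $H(\x_u,\z_u)=f(\x_u+\z_u)$. By \eqref{e:lindley}, $\x_o$ differs from $\x_u+\z_u$ by at most $3a$, and only if $\varphi_u\le3ay$. In that case $f$ vanishes at both points unless $|\z_u|\ge r/2$.

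\emph{Two big entries $u,u'$.} Each makes its only move where the two paths merge. The other children of that vertex have size below $a$, since there is no double tributary. So $\z_u=\x_{u'}+O(a)$, $\z_{u'}=\x_u+O(a)$ and $\x_o=\x_u+\x_{u'}+O(a)$.

In all three cases $|\Sigma|\le Ca$, and $\Sigma=0$ unless some big entry has $|\z_u|\ge r/2$. This last event has probability at most $Cq\delta$, by Lemma~\ref{l:dens}(1), Lemma~\ref{l:restart} and \eqref{e:max}.
\end{proof}

A first consequence is that the jumps of $Z$ follow the law of the flux.

\begin{lemma}\label{l:prop}
There is $\nu_y\asymp1$ such that, for $s\le Cq^2$ and every $h\in\cT^1_y$ vanishing on $(-\infty,y/2]$,
\[
\cL^s_y(h)=\nu_y\,\EE[h(\varphi_o)e^{-sV_o}]+O(aq).
\]
\end{lemma}

\begin{proof}
For $\x=(x_1,x_2)$, put $g(\x)=\min(x_2,1)-\min(x_2,r_0)$ and $\tilde h(\x)=h(yx_1)e^{-sx_2/q^2}$. If $r_0$ is small enough, \eqref{e:vol} and \eqref{e:vol2} give $\EE g(\x_o)\asymp q$ and $\EE g(\bZ_b)\asymp\delta$. Apply Lemma~\ref{l:bal} with $H(\x,\z)=g(\x)\tilde h(\z)-\tilde h(\x)g(\z)$ and $f=0$. Dividing by $b\,\EE g(\x_o)$ gives the claim, with $\nu_y=\EE g(\bZ_b)/(b\,\EE g(\x_o))$.
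\end{proof}

\section{The approximate quadratic equation}\label{s:quad}

\begin{proposition}\label{p:local}
There is $\eta\in(0,\beta/10]$ such that, for all large $Y$ and all $s\le q(Y)^2$, some polynomial $P_{Y,s}$ of degree at most $4$ satisfies
\[
|\psi_Y(\lambda,s)^2-P_{Y,s}(\lambda)|\le CY^{-\eta}q(Y)^2\qquad\text{for }0\le\lambda\le1/Y .
\]
\end{proposition}

\begin{proof}
Define $y$ by $Y=\rho y$ with $\rho=\delta(y)^{-1/50}$. We work at scale $y$, so that $a=\rho^{-5}$. Let $\mathcal D=\cL^s_y*\cL^s_y$. Then $|\mathcal D(f)|\le Cq^2$ for $f\in\cT^4_y$. We first show that
\begin{equation}\label{e:supp}
|\mathcal D(f)|\le Caq^2\qquad\text{if $f\in\cT^4_y$ vanishes on }(-\infty,3y].
\end{equation}
Let $\omega$ be smooth, with $\omega(x)+\omega(-x)=1$ and $\omega=0$ on $(-\infty,-1]$. Put
\[
H_0(x,z)=f(x+z)\,\omega\big((x-z)/y\big),\qquad G(x)=\Lambda^s_b\big(H_0(x,\cdot)\big).
\]
We have $H_0(x,z)+H_0(z,x)=f(x+z)$, so $\mathcal D(f)=2\cL_y^s(G)/b$. We also have $H_0(x,0)=f(x)$, and $H_0(x,z)=0$ for $x\le y$. Thus $G$ vanishes on $(-\infty,y]$, and $G/(C\delta)\in\cT_y^1$.

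Apply Lemma~\ref{l:bal} to $H(\x,\z)=H_0(yx_1,yz_1)e^{-s(x_2+z_2)/q^2}$. It gives $\EE[G(\varphi_o)e^{-sV_o}]=O(a\delta q)$. By Lemma~\ref{l:prop}, $\cL_y^s(G)=O(a\delta q)$, which proves \eqref{e:supp}.

Now let $\chi$ be a smooth cutoff at scale $y$, equal to $1$ on $[-3y,3y]$ and supported in $[-4y,4y]$. Up to a negligible term,
\[
\psi_y(\lambda,s)^2=\mathcal D(e^{-\lambda x}\chi)+\mathcal D\big(e^{-\lambda x}(1-\chi)\mathbf 1_{x>0}\big).
\]
The second term is $O(\rho^{-5}q^2)$ by \eqref{e:supp}. In the first, replace $e^{-\lambda x}$ by its Taylor polynomial of degree $4$. For $\lambda\le1/Y$ this costs $O((\lambda y)^5q^2)=O(\rho^{-5}q^2)$. By Lemma~\ref{l:comp}, $\rho^{-5}q^2\le Cq(Y)^2/\rho$, and $\psi_y$ may be replaced by $\psi_Y$.
\end{proof}

For $s=0$, one polynomial serves at all scales.

\begin{proposition}\label{p:global}
For each $m$ there is a nonzero polynomial $P_m(\lambda)=\sum_{k=1}^4\pi_k(m)\lambda^k$, with coefficients bounded uniformly in $m$, with the following property. Write $|P_m|(\lambda)=\sum_k|\pi_k(m)|\lambda^k$. Then for all large $y$, uniformly in $m$,
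\begin{equation}\label{e:global}
q(y)^2\asymp|P_m|(1/y),\qquad |\psi_y(\lambda)^2-P_m(\lambda)|\le Cy^{-\eta}q(y)^2\quad\text{for }0\le\lambda\le1/y .
\end{equation}
\end{proposition}

\begin{proof}
Since $\psi_y(0)=0$, we may drop the constant term of $P_{y,0}$. Let $v(n)\in\R^4$ be the coefficient vector of $l\mapsto P_{2^n,0}(2^{-n}l)$. By \eqref{e:coer}, $|v(n)|\asymp q(2^n)^2$. By Lemma~\ref{l:comp}, $|v_k(n+1)-2^{-k}v_k(n)|\le C2^{-\eta n}|v(n)|$ for each $k$. Lemma~\ref{l:lev} gives \eqref{e:global} for dyadic $y$, and Lemma~\ref{l:comp} extends it to all $y$. Taking one fixed $y$ shows that the coefficients are bounded.
\end{proof}

We shall also need to follow the sign of $\psi$. If $\psi_y(1/y)$ takes both signs on $[y_1,\infty)$, then
\begin{equation}\label{e:root}
|P_m(\lambda)|\le C\lambda^\eta|P_m|(\lambda)\qquad\text{for some }\lambda\in(0,1/y_1].
\end{equation}
Indeed, the signs differ at some $y$ and $Y\in[y,2y]$. Either $\psi_y$ vanishes in $[1/Y,1/y]$, or $\psi_y(1/Y)$ and $\psi_Y(1/Y)$ have opposite signs. In the second case both are $O(y^{-\eta}q)$ by Lemma~\ref{l:comp}. In both cases \eqref{e:global} gives \eqref{e:root}.

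\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{The three phases}

Let $k(m)$ be the smallest $k$ with $\pi_k(m)\ne0$.

\begin{lemma}\label{l:limit}
Fix $m$ and let $k=k(m)$. Then $k\le3$ and $\pi_k>0$. As $y\to\infty$, the process $(y^{-1}Z_{ty^{k/2}})_{t\ge0}$ converges to the L\'evy process $X$ with $\EE e^{-lX_t}=e^{t\Psi(l)}$, where
\[
\Psi(l)=-\sqrt{\pi_1l}\ \text{ if }k=1,\qquad \Psi(l)=\sqrt{\pi_k}\,l^{k/2}\ \text{ if }k=2,3 .
\]
If $k$ is odd, $p^{k/2}\PP(\varphi_o\ge p)$ converges to a limit in $(0,\infty)$.
\end{lemma}

\begin{proof}
By \eqref{e:global}, $q\asymp y^{-k/2}$ and $y^k\psi_y(l/y)^2\to\pi_kl^k$ uniformly on $[0,1]$. So $\pi_k>0$. By \eqref{e:root} the sign is eventually constant, and $y^{k/2}\psi_y(l/y)\to\Psi(l)=\pm\sqrt{\pi_k}\,l^{k/2}$. Convexity forces the sign $-$ for $k=1$ and the sign $+$ for $k\ge3$. In every case $\Psi$ is the exponent of a L\'evy process $X$. Its L\'evy measure $\Pi$ is $cx^{-1-k/2}dx$ on $(0,\infty)$ if $k$ is odd, and is zero if $k$ is even.

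By Lemma~\ref{l:restart}, $O(1/\delta)$ successive increments of $Z$ over intervals of length $b$ may be replaced by independent copies of $\max(Z_b,-y)$. Since $(1+b\psi_y(l/y))^{ty^{k/2}/b}\to e^{t\Psi(l)}$, the finite-dimensional laws converge. Tightness follows from Aldous's criterion, using \eqref{e:max} and Lemma~\ref{l:restart}. The convergence criterion for triangular arrays gives $y^{k/2}\cL_y(h(\cdot/y))\to\Pi(h)$ for $h\in\cT^1_1$ vanishing on $(-\infty,1/2]$. By Lemma~\ref{l:prop},
\begin{equation}\label{e:tail}
\nu_y\,y^{k/2}\,\EE h(\varphi_o/y)\longrightarrow\Pi(h).
\end{equation}

Suppose that $k=4$, or that $k=2$ with the sign $-$. Then $X$ is a Brownian motion or a positive drift. So for suitable constants $K$ and $K'$, we have $\PP(Z_t\ge y,\ V_{o_t}\le K'y^k)\ge c$ for all $t\in[Ky^{k/2},2Ky^{k/2}]$. Since $\varphi_{o_t}\ge Z_t$, summing over $t$ with \eqref{e:mt} gives $\PP(\varphi_o\ge y)\ge cy^{-k/2}$. This contradicts \eqref{e:tail}, because $\Pi=0$.

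Finally let $k$ be odd. Apply Lemma~\ref{l:prop} at the scales $y$ and $Y\in[y,2y]$ to one smooth function $h$, with $h=0$ below $y$ and $\cL_y(h)\asymp q$. With Lemma~\ref{l:comp}, we get $\nu_Y/\nu_y=1+O(y^{-\eta})$. So $\nu_y$ converges, and \eqref{e:tail} gives the tail of $\varphi_o$.
\end{proof}

\paragraph{The supercritical phase.} By \eqref{e:vol}, $V_{o_t}/t^2$ is tight in $(0,\infty)$. Lemmas~\ref{l:j} and~\ref{l:limit} therefore show that $k(m)=1$ if and only if $j(m)>0$, that is, $m>m_c$. Since $\theta$ is nondecreasing and $j=\int\theta$, this proves (iii). The same lemmas show that $V_{o_t}/t^2$ has a limit law with Laplace transform $\exp(-\sqrt{l\pi_1/j})$. This law does not depend on $m$, so for some constant $c_0>0$,
\begin{equation}\label{e:pi1}
\pi_1(m)=c_0\,j(m).
\end{equation}

\paragraph{The critical point.} Let $k=k(m_c)\in\{2,3\}$. Apply Lemma~\ref{l:comp} to $m_c$ and $m$, with $Y=y=|m-m_c|^{-1/20}$. It gives $|P_m-P_{m_c}|\le Cy^{-k-\eta}$ on $[0,1/y]$. Hence
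\begin{equation}\label{e:hold}
|\pi_i(m)-\pi_i(m_c)|\le C|m-m_c|^{c}\qquad\text{for }i\le k .
\end{equation}
It also gives $\psi_y(1/y)>0$ for the parameter $m$. If $m>m_c$, the sign is negative at larger scales. So by \eqref{e:root}, as $m\downarrow m_c$ there are $\lambda_m\to0$ with
\begin{equation}\label{e:root2}
P_m(\lambda_m)=o\big(|P_m|(\lambda_m)\big).
\end{equation}
If $k=2$ this is impossible, because $\pi_1(m)>0$, $\pi_2(m)\ge c$, and the other coefficients are bounded. Hence $k(m_c)=3$. The tail of $\varphi_o$ and the scaling limit in (ii) now follow from Lemma~\ref{l:limit} and \eqref{e:lindley}.

\paragraph{The subcritical phase.} Couple the arrivals monotonically in $m$. Counting only the extra cars on the ray, we see that for $m<m'$,
\begin{equation}\label{e:sprinkle}
Z_t(m')-Z_t(m)\text{ is at least a Poisson variable of mean }(m'-m)t .
\end{equation}
We know that $Z_t(m_c)=o(t)$ in probability. So for $m<m_c$ the walk has a negative drift, and $k(m)=2$. By \eqref{e:lindley}, the proportion of empty vertices tends to $D(m)=\sqrt{\pi_2(m)}$.

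For any $\eps>0$ and large $p$, Lemma~\ref{l:climb} applies with $t=3y/D$, $n=p^K$ and $I\asymp\log p$. It gives $\PP(\varphi_o\ge p)\le Cp^{-K/2}+p^K(2\eps)^{c\log p}$. Since $K$ and $\eps$ are arbitrary, this proves (i).

\subsection{Behavior near the threshold}\label{s:near}

Let $m$ be close to $m_c$. Write $\xi(m)=-\pi_2(m)$ and $\pi_*=\pi_3(m_c)>0$. For $m<m_c$, we have $\xi=-D^2$, which is monotone. For $m\downarrow m_c$, \eqref{e:root2} gives
\[
\xi\ge(1-o(1))(\pi_1/\lambda_m+\pi_*\lambda_m)\ge(2-o(1))\sqrt{\pi_1\pi_*}.
\]
On the other hand, \eqref{e:global} gives $P_m(\lambda)\ge-o(|P_m|(\lambda))$ at $\lambda=\sqrt{\pi_1/\pi_*}$, which is the reverse inequality. With \eqref{e:pi1},
\begin{equation}\label{e:double}
\xi(m)\sim2\sqrt{c_0\pi_*\,j(m)}\qquad\text{as }m\downarrow m_c .
\end{equation}
In particular $q(y)\asymp y^{-3/2}$ for large $y\le1/|\xi(m)|$, on both sides of $m_c$. Take $y=1/|\xi(m)|$ and $t=cy^{3/2}$, and compare \eqref{e:max} with \eqref{e:sprinkle}. This gives
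\begin{equation}\label{e:apriori}
|m-m_c|\le C|\xi(m)|^{1/2}.
\end{equation}

We want to show that $\xi$ vanishes linearly at $m_c$. The reason is that $\xi$ is almost convex.

\begin{lemma}\label{l:convex}
There is $\gamma>0$ such that, for every small $w>0$, some convex function $\Phi_w$ satisfies $|\Phi_w(m)-\xi(m)|\le Cw^{1+\gamma}$ for all $m$ near $m_c$ with $|\xi(m)|\le w$.
\end{lemma}

\begin{proof}
Put
\[
\rho=w^{-\gamma},\qquad Y=\frac1{w\rho},\qquad y=\frac Y{\rho^{10}},\qquad s=Y^{-3},\qquad t=\delta(y)^{1/2}y^{3/2}.
\]
Take $\gamma$ so small that $y^{-\eta}\le\rho^{-200}$. By \eqref{e:hold} and \eqref{e:apriori}, we may also assume that $|\pi_3(m)-\pi_*|\le\rho^{-5}$ whenever $|\xi(m)|\le w$. Define
\[
\Phi(m)=Y^{1/2}t^{-1}\,\EE\big[Z_te^{-sV_{o_t}}\big].
\]
This function is convex. Indeed, consider the nondecreasing functions of $(A_v)$ whose second differences, pure and mixed, are all nonnegative. This class is closed under sums and under $x\mapsto x_+$, so it contains $Z_t$ for a fixed tree. The second derivative in $m$ of a Poisson mean is the sum of the means of these differences. We now compute $\Phi(m)$ for $|\xi(m)|\le w$.

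\emph{Step 1: the equation.} Let $X=\max(Z_t,-y)/Y$, and
\[
\Xi(z)=Y^{3/2}t^{-1}\big(\EE[e^{-zX-sV_{o_t}}]-1\big),\qquad 0\le z\le\rho^{10}.
\]
Replacing $V_{o_t}$ by $U_t$ changes the expectation by $O(\sqrt s)$. So by \eqref{e:lin}, $\Xi(z)=Y^{3/2}\psi_y(z/Y,s)+O(\rho^{-100})$. The number $\alpha=-\Xi(0)$ does not depend on $m$, and $\alpha\asymp1$ by \eqref{e:vol2}.

We have $|\psi_y(\lambda,s)-\psi_y(\lambda)|\le C\sqrt s\le C\rho^{-15}q(y)$. Hence the coefficients of $\lambda^k$ in $P_{y,s}$ and $P_m$ differ by $O(\rho^{-15}y^{k-3})$. Proposition~\ref{p:local} then gives, for some number $\zeta$,
\begin{equation}\label{e:Xi}
\Xi(z)^2=\alpha^2+\zeta z-Y\xi z^2+\pi_*z^3+O\big(\rho^{-5}(z^2+z^3)+\rho^{-80}\big).
\end{equation}
Here $|Y\xi|\le1/\rho$.

\emph{Step 2: a double root determines $\zeta$.} Let $R(z)=\alpha^2/z-Y\xi z+\pi_*z^2$. Then \eqref{e:Xi} reads
\[
\Xi(z)^2/z=\zeta+R(z)\big(1+O(\rho^{-5})\big).
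\]
The left side is nonnegative. It also vanishes somewhere, because $\Xi(0)<0<\Xi(\rho^{10})$. For this last inequality, note that the convex function $y^{3/2}\psi_y(l/y)$ has square close to $\pi_*l^3$, so it is close to $\sqrt{\pi_*}$ at $l=1$. Therefore
\[
\zeta=-\min R+O(\rho^{-5})=-R_*+z_*Y\xi+O(\rho^{-2}).
\]
Here $R_*$ and $z_*\asymp1$ are the minimum and the minimizer of $\alpha^2/z+\pi_*z^2$. They do not depend on $m$.

\emph{Step 3: $\zeta$ determines $\Phi$.} Let $n=Y^3\log^2Y$ and $p=\rho Y$. At scales comparable to $p$, we have $q\asymp p^{-3/2}$. So by \eqref{e:vol} and \eqref{e:max}, Lemma~\ref{l:climb} applies for any fixed $I$, with the time $\rho^{3/4}Y^{3/2}$ and $\eps=\rho^{-1/2}$. Hence
\[
\PP(Z_t\ge p,\ V_{o_t}\le n)\le n\,\PP(\varphi_o\ge p,\ V_o\le n)
\]
is negligible. On $\{V_{o_t}>n\}$ the factor $e^{-sV_{o_t}/2}$ is negligible. By Cauchy--Schwarz, the event $\{X>\rho\}$ contributes negligibly to $\EE[X^2e^{-sV_{o_t}}]$. This expectation is therefore $O(\rho^2tq(y))$, by \eqref{e:lin}. Taylor's formula gives
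\[
\Xi(z)=-\alpha-z\Phi(m)+O(\rho^{17}z^2)\qquad\text{at }z=\rho^{-20}.
\]
By \eqref{e:Xi}, $\Xi$ does not vanish on $[0,z]$, and $\Xi(z)=-\alpha-\zeta z/(2\alpha)+O(z^2)$. So $2\alpha\Phi(m)=\zeta+O(\rho^{-3})$.

The convex function $\Phi_w=(2\alpha\Phi+R_*)/(z_*Y)$ is thus within $C\rho^{-2}/Y=Cw^{1+\gamma}$ of $\xi$.
\end{proof}

\begin{proof}[Proof of (iv)]
Let $\sigma_\pm(\eps)=|\xi(m_c\pm\eps)|/\eps$. On the interval between $m_c$ and $m_c\pm\eps$, we have $|\xi|\le2|\xi(m_c\pm\eps)|$, by monotonicity and \eqref{e:double}. So Lemma~\ref{l:convex} gives, for $\tau\in[1/2,1]$,
\[
\xi(m_c\pm\tau\eps)\le\tau\,\xi(m_c\pm\eps)+C|\xi(m_c\pm\eps)|^{1+\gamma}.
\]
By \eqref{e:hold}, this means that
\[
\sigma_+(\tau\eps)\le(1+C\eps^c)\,\sigma_+(\eps),\qquad \sigma_-(\tau\eps)\ge(1-C\eps^c)\,\sigma_-(\eps).
\]
By iteration, these bounds hold for all $\tau\in(0,1]$, with a larger $C$. So as $\eps\downarrow0$, $\sigma_+$ has a limit in $[0,\infty)$ and $\sigma_-$ has a limit in $(0,\infty]$.

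Now apply Lemma~\ref{l:convex} with $w=2\max|\xi(m_c\pm\eps)|$. It gives $\xi(m_c+\eps)+\xi(m_c-\eps)\ge-Cw^{1+\gamma}$, and hence $\sigma_-\le(1+o(1))\sigma_+$. So both limits are positive and finite.

The asymptotics of $D$ and $j$ follow from $\xi=-D^2$ and \eqref{e:double}. That of $\theta$ follows because $\theta$ is monotone and $j=\int\theta$. In particular $\theta(m_c)=0$.
\end{proof}

\subsection{The size of the fully parked tree}

It remains to estimate $\PP(|\mathfrak c|\ge n)$ at $m_c$. We write $\PP_m$ when the parameter is not $m_c$.

For the upper bound, raise the parameter to $m=m_c+2/y$. Every extra car that arrives on $\mathfrak c$ leaves through $o$. So by Lemma~\ref{l:dens}(1) and (iv),
\[
\PP(|\mathfrak c|\ge y^2)\le2\,\PP_m(\varphi_o\ge y)\le Cy^{-3/2}.
\]

For the lower bound, let $m=m_c-K/y$ with $K$ a large constant. By \eqref{e:global}, (iv) and convexity,
\[
y^{3/2}\psi_y(l/y)\longrightarrow l\sqrt{C_2^2K+\pi_*l}.
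\]
Now $\psi_y(1/y)-2\psi_y(1/2y)$ is the integral of $(1-e^{-\max(x,-y)/2y})^2$ against $\cL_y$. So Lemma~\ref{l:prop} gives $\limsup y^{3/2}\,\PP_m(\varphi_o\ge y)\le CK^{-1/2}$.

The arrivals at $m$ are obtained from those at $m_c$ by deleting each car independently with probability $K/(ym_c)$. Exactly $|\mathfrak c|+\varphi_o$ cars arrive on $\mathfrak c$. If $2y\le\varphi_o\le3y$ and $|\mathfrak c|\le cy^2/K$, then with probability at least $1/2$ at most $y$ of them are deleted, and the flux stays at least $y$. Hence
\[
\PP(|\mathfrak c|>cy^2/K)\ge\PP(2y\le\varphi_o\le3y)-2\,\PP_m(\varphi_o\ge y)\ge c'y^{-3/2}.
\]
This completes the proof of Theorem~\ref{t:main}.\qed

\section{Proof of Theorem \ref{t:usf}}\label{s:usf}

Let $d\ge9$. For $S\subset\Z^d$, let $F^S$ be the wired uniform spanning forest in which $S$ is identified with the point at infinity, viewed as a subgraph of $\Z^d$. Write $\langle x\rangle=1+|x|$, let $B(r)$ be the ball of radius $r$ around $o=0$, and let $G$ be the Green function of simple random walk. We use four known facts. The first two also hold when $\Z^d$ is replaced by the complement of a finite set, provided that it is connected.
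\begin{itemize}
\item[(F1)] (Wilson's algorithm \cite{BLPS}.) $F^S$ is generated by loop-erased random walks, started from the vertices in any order and stopped on $S$ or on earlier paths. So each finite component contains exactly one vertex of $S$. Given the union $\Gamma$ of the rays of finitely many vertices, the rest of $F^\emptyset$ has the law of $F^\Gamma$.
\item[(F2)] If $S\subset S'$, then $F^{S'}\subset F^S$ in a suitable coupling. This is a consequence of negative association; see \cite{BLPS}.
\item[(F3)] The trees of $F^\emptyset$ are one-ended \cite{BLPS}. The component of $0$ in $F^{\{0\}}$ has at least $n$ vertices with probability at most $Cn^{-1/2}$ \cite{Hut}.
\item[(F4)] The probability that $k$ given points lie in one tree of $F^\emptyset$ is at most $C_k\max_\tau\prod_{xx'\in\tau}\langle x-x'\rangle^{4-d}$, where $\tau$ ranges over the trees on these points \cite[Theorem 4.3]{BKPS}.
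\end{itemize}
The tree $T$ of the origin is unimodular by translation invariance. By (F1) and (F2), $T_o$ and each bush are dominated by the component in (F3). So $\EE\min(V_{o_t},n)\le C(t+1)\sqrt n$, which gives (V). Summing (F4) over one leaf at a time gives, for every $f\ge0$,
\begin{equation}\label{e:mom}
\EE\Big(\sum_{w\in T}f(w)\Big)^k\le C_k\Big(\sup_z\sum_w\langle z-w\rangle^{4-d}f(w)\Big)^k .
\end{equation}

We turn to (M). Let $W\subset\Z^d$ be the vertex set of $T_o$, and let $\partial W$ be its outer boundary. Given $T_o$ as a subgraph of $\Z^d$, and given $o_1$, the rest of the forest is the wired uniform spanning forest of $\Z^d\setminus W$. This is clear in finite volume, and it passes to the limit because the conditioning is a local event.

We use scales
\[
L\ll M\ll t_0\ll t_1\ll R\ll g .
\]
Each is a sufficiently large power of the previous one, with exponents depending only on $d$. An event is \emph{likely} if its probability is at least $1-C/L$.

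\subsection{Regular subtrees}

Call $z$ \emph{free} if $\sum_{w\in W}G(z,w)\le1/2$. Fix $N$, and call $W$ \emph{regular} if:
\begin{itemize}
\item[(R1)] $|W|\le L^N$;
\item[(R2)] $|W\cap B(r)|\le Lr^4$ for all $r\ge1$;
\item[(R3)] every $x\in\partial W$ is joined to a free point by a path of length at most $L$ in $\Z^d\setminus W$.
\end{itemize}

\begin{lemma}\label{l:reg}
The set $W$ is regular with probability $1-O(L^{-N/2})$.
\end{lemma}

\begin{proof}
Use (V) for (R1). For (R2), use \eqref{e:mom} with $f=\mathbf 1_{B(r)}$, for dyadic $r\le2L^N$ and large $k$.

For (R3), fix $x\in B(L^N+1)$ and condition on the rays of $0$ and $x$. On the event $x\notin W$, the ray $(x_i)$ avoids $W$. By (F1) and (F2), $W$ is then dominated by an independent copy of $T$. Take $f(w)=\sum_{i=1}^LG(x_i,w)$. The supremum in \eqref{e:mom} is at most $C\sup_z\sum_{i\le L}\langle z-x_i\rangle^{6-d}\le CL^{6/d}$. If none of $x_1,\dots,x_L$ is free, then $\sum_Wf\ge L/2$. This has probability $O(L^{-k(1-6/d)})$ for every $k$. Now sum over $x$.
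\end{proof}

Fix a regular $W$. Let $Y$ be a simple random walk on $\Z^d$ started outside $W$. Let $X$ start at the same point and make the same steps, except that a step into $W$ is \emph{blocked} and $X$ stays put. The walk $X$ can be used in Wilson's algorithm on $\Z^d\setminus W$.

\begin{lemma}\label{l:block}
For any starting point, with probability $1-O(e^{-cL})$ at most $M$ steps are blocked. In that case $|X_t-Y_t|\le M$ for all $t$.
\end{lemma}

\begin{proof}
Let $Q$ be the transition matrix of $X$ watched on the non-free points of $\partial W$ and killed at free points. It is symmetric and nonnegative, and $(1-Q)^{-1}$ is a restriction of the killed Green function. So the norm of $(1-Q)^{-1}$ is the supremum of $\sum_{\partial W}f^2/\mathcal E(f)$, over functions $f$ that vanish at free points. Here $\mathcal E$ is the Dirichlet form of $X$.

Apply Cauchy--Schwarz along the paths of (R3). Each edge lies on at most $CL^d$ of them, so this supremum is at most $CL^{d+1}$. Hence $\|Q\|\le1-cL^{-d-1}$. The probability of more than $L^{d+2}$ visits to $\partial W$ before reaching a free point is therefore at most $|\partial W|^{1/2}e^{-cL}$.

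From a free point, with probability at least $1/2$ no further step is blocked. Allowing $L$ trials, we get at most $2L^{d+3}\le M$ blocked steps with the stated probability.
\end{proof}

\subsection{Coupling the rays}

Start $X$ and $Y$ from $o_1$, and let $Y'_t=Y_t+X_{t_0}-Y_{t_0}$. We use the Gaussian bounds
\[
\sum_{n\ge t}p_n(z)\le C(|z|+\sqrt t)^{2-d},\qquad \sum_{n\ge t}(n+1)p_n(z)\le C(|z|+\sqrt t)^{4-d}
\]
for the transition probabilities $p_n$ of simple random walk, where $t\ge1$. By (R2), $Y$ comes within distance $M+1$ of $W$ after time $t_0$ with probability at most $CM^dLt_0^{(6-d)/2}$. So it is likely that $X_t=Y'_t$ for all $t\ge t_0$. It is also likely that $Y'$ avoids $B(t_0+1)$ after time $t_1/2$.

Finally, it is likely that $Y$ has a cut time $\tau\in[t_1/2,t_1]$. To see this, split the interval into $t_1^{1/10}$ pieces of equal length $l$. The midpoints are cut times of their own pieces independently, each with probability at least $c$. Each such local cut time fails to be a global one with probability $O(l^{2-d/2})$.

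On these events $\tau$ is a cut time of both $X$ and $Y'$. Their loop-erasures $\gamma$ and $\gamma'$ thus share a terminal segment $\gamma^*$, and their initial segments lie in $B(2t_1)$. Call the vertices of $\gamma^*$ after its first $R$ steps \emph{far}. They belong to $X[R,\infty)$. Call the other vertices of $\gamma$ and $\gamma'$ \emph{near}. There are at most $3R$ of them, all in $B(3R)$.

\subsection{Coupling the bushes}

Given $X$ and $Y$, let $F$ be the forest of $\Z^d\setminus W$ wired at $\gamma$, and let $F'=F^{\gamma'}$. By (F1), the components of $F$ along $\gamma$ have the conditional law of $(\B_t)_{t\ge1}$. The components of $F'$ along $\gamma'$, after the first one, have the unconditional law, since $\gamma'$ is a translate of the loop-erasure of $Y$. All these components are finite.

Let $S=W\cup\partial W\cup B(2t_1)$, so that $|S\cap B(r)|\le Ct_1^dr^4$. Let $F^*=F^{S\cup\gamma^*}$. Since $\partial W\subset S$, this is also the forest of $\Z^d\setminus W$ wired at $(S\setminus W)\cup\gamma^*$. By (F2), we can couple the three forests so that $F^*\subset F\cap F'$.

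The component of a ray vertex $v$, in $F$ or in $F'$, is then the union of the $F^*$-components of $v$ and of the points of $S$ that it contains. In particular, the far components of $F$ and $F'$ coincide unless one of them meets $S$.

To bound the probability of this event, start Wilson's algorithm at $w\in S$. Its walk must hit $X[R,\infty)$. By Lemma~\ref{l:block}, two independent simple random walks must then come within distance $2M$, one of them after time $R$. Up to an error $O(|S|e^{-cL})$, the total probability is at most
\[
CM^d\sum_{w\in S}(|w|+\sqrt R)^{4-d}\le CM^dt_1^dR^{(8-d)/2}\le C/L .
\]
This is where we need $d\ge9$.

In the same way, a near component meets $S\setminus B(R^2)$ with probability at most
\[
CRM^d\sum_{w\in S\setminus B(R^2)}|w|^{2-d}+O(|S|e^{-cL})\le C/L .
\]
If this does not happen, the near components are covered by the $F^*$-components of the wired vertices in $B(R^2)$. By (F2) and (F3), these have more than $g$ vertices in total with probability at most $CR^{2d}/\sqrt g\le C/L$.

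So for regular $W$, it is likely that the two sequences of bushes are $g$-close. Write $g=L^K$ and $\kappa=1/(2K)$; these exponents do not depend on $N$. For large $L$, an abstract tree $\mathfrak t$ is $g$-good as soon as $\PP(W\text{ is not regular}\mid T_o=\mathfrak t)\le1/L$. By Lemma~\ref{l:reg} and Markov's inequality, $T_o$ fails this condition with probability $O(L^{1-N/2})$. Since $N$ is arbitrary, (M) holds.\qed

\appendix
\section{Perturbed linear recursions}\label{s:app}

The following is a case of the discrete Levinson theorem (see \cite{BL}). We include the proof because we need uniform constants.

\begin{lemma}\label{l:lev}
Let $\mathsf A=\mathrm{diag}(2^{-1},\dots,2^{-4})$ and $\eta\in(0,1)$. Suppose that $v(n)\in\R^4\setminus\{0\}$ satisfies $|v(n+1)-\mathsf Av(n)|\le C2^{-\eta n}|v(n)|$ for $n\ge n_1$. Then there is $\pi\in\R^4$ such that $|v(n)-\mathsf A^n\pi|\le C'2^{-\eta n}|\mathsf A^n\pi|$ for $n\ge n_0$. The constants $C'$ and $n_0$ depend only on $C$, $\eta$ and $n_1$.
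\end{lemma}

\begin{proof}
Write $v(n+1)=(\mathsf A+R_n)v(n)$ with matrices $R_n$ of norm at most $C2^{-\eta n}$. For each $k$, we look for a solution $2^{-kn}w(n)$ of this linear recursion. With $r(l)=2^kR_lw(l)$, it suffices that
\[
w_i(n)=\sum_{l=n_0}^{n-1}2^{(k-i)(n-1-l)}r_i(l)\quad(i>k),\qquad
w_i(n)=\mathbf 1_{i=k}-\sum_{l\ge n}2^{(k-i)(n-1-l)}r_i(l)\quad(i\le k).
\]
For large $n_0$, the right sides define a contraction on bounded sequences. Its fixed point satisfies $w(n)=e_k+O(2^{-\eta n})$, because $\eta<1$. The four solutions obtained in this way form a basis. Take for $\pi$ the coordinates of $v$ in this basis.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ald} D. Aldous. Asymptotic fringe distributions for general families of random trees. \emph{Ann. Appl. Probab.} 1 (1991).
\bibitem{ACCH} D. Aldous, A. Contat, N. Curien and O. H\'enard. Parking on the infinite binary tree. arXiv:2205.15932.
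\bibitem{AL} D. Aldous and R. Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} 12 (2007).
\bibitem{BKPS} I. Benjamini, H. Kesten, Y. Peres and O. Schramm. Geometry of the uniform spanning forest: transitions in dimensions 4, 8, 12, \dots\ \emph{Ann. of Math.} 160 (2004).
\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres and O. Schramm. Uniform spanning forests. \emph{Ann. Probab.} 29 (2001).
\bibitem{BL} Z. Benzaid and D. A. Lutz. Asymptotic representation of solutions of perturbed systems of linear difference equations. \emph{Stud. Appl. Math.} 77 (1987).
\bibitem{BP} A. Bou-Rabee and C. Panagiotis. Sharpness and critical scaling of parking. arXiv:2609.02820.
\bibitem{Chen} L. Chen. Enumeration of fully parked trees. arXiv:2103.15770.
\bibitem{CRTZ} C. Connaughton, R. Rajesh, R. Tribe and O. Zaboronski. Non-equilibrium phase diagram for a model with coalescence, evaporation and deposition. arXiv:1211.3576.
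\bibitem{Con1} A. Contat. Sharpness of the phase transition for parking on random trees. \emph{Random Structures Algorithms} 61 (2022).
\bibitem{Con2} A. Contat. Parking on trees with a (random) given degree sequence and the frozen configuration model. arXiv:2312.04472.
\bibitem{CC1} A. Contat and N. Curien. Parking on Cayley trees and frozen Erd\H{o}s--R\'enyi. arXiv:2107.02116.
\bibitem{CC2} A. Contat and N. Curien. Universality for catalytic equations and fully parked trees. arXiv:2503.17348.
\bibitem{CL} A. Contat and L. Laulin. Parking on the random recursive tree. arXiv:2501.03195.
\bibitem{CH} N. Curien and O. H\'enard. The phase transition for parking on Galton--Watson trees. \emph{Discrete Analysis} 2022:1.
\bibitem{DGJLS} M. Damron, J. Gravner, M. Junge, H. Lyu and D. Sivakoff. Parking on transitive unimodular graphs. arXiv:1710.10529.
\bibitem{GP} C. Goldschmidt and M. Przykucki. Parking on a random tree. \emph{Combin. Probab. Comput.} 28 (2019).
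\bibitem{Hut} T. Hutchcroft. Universality of high-dimensional spanning forests and sandpiles. \emph{Probab. Theory Related Fields} 176 (2020).
\bibitem{Jones} O. D. Jones. Runoff on rooted trees. \emph{J. Appl. Probab.} 56 (2019).
\bibitem{LP} M.-L. Lackner and A. Panholzer. Parking functions for mappings. \emph{J. Combin. Theory Ser. A} 142 (2016).
\bibitem{MKB} S. N. Majumdar, S. Krishnamurthy and M. Barma. Phase transition in the Takayasu model with desorption. arXiv:cond-mat/0001277.
\bibitem{Raj} R. Rajesh. Nonequilibrium phase transitions in models of adsorption and desorption. arXiv:cond-mat/0401193.
\end{thebibliography}

\end{document}
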